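# Learning Mixtures of $k$ Product Distributions: The Exponent Is $\Theta(k^{2/3})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mixtures of product distributions on $\{0,1\}^n$ are a basic model for binary measurements of an unobserved class. For fixed $k$, a mixture of $k$ components can be learned in time polynomial in $n$, but the exponent has remained open, with known bounds $O(k^2)$ and $\Omega(\sqrt k)$. We determine it up to a constant factor. We prove that the largest set of bits that can be dependent in such a mixture, while all its proper subsets are independent, has size $\Theta(k^{2/3})$. We then give a method-of-moments learner that reaches total variation error $\varepsilon$ in time $f(k,\varepsilon)\,n^{O(k^{2/3})}$. A matching lower bound holds unconditionally for statistical query algorithms, and for all algorithms under the usual hardness conjecture for sparse parity with noise.

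## 1 Introduction

Many data sets consist of binary measurements that are independent once an unobserved class is known. Examples include answers to a questionnaire, labels from several annotators, and repeated noisy observations of an edge in a network. The resulting distribution is a mixture of product distributions.

When every measurement is backed up by others that carry the same information, low-order moments reveal the model. However, a few measurements can be jointly dependent although each smaller group of them is independent, and finding them calls for a search. We investigate how large such a group can be and what it costs a learner.

### 1.1 Problem setup

Let $L\in[k]$ be an unobserved label with $\mathbb P(L=j)=w_j$. Given $L=j$, the bits $x_1,\dots,x_n$ are independent with mean vector $\mu_j$. We write $P_j$ for their law and $P=\sum_j w_jP_j$. Restrictions to $S\subseteq[n]$ are denoted by $x_S$, $P_j^S$ and $\mu_j^S$. No assumption is made on the weights or the means.

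A *learner* receives $k$, $\varepsilon$ and independent samples from $P$. With probability at least $2/3$ it must output a distribution $Q$ with $\mathrm{TV}(P,Q)\le\varepsilon$, given by procedures that sample from $Q$ and evaluate $Q(x)$. The parameters themselves are not identifiable in general.

We call a quantity *constant* if it depends only on $k$ and $\varepsilon$. The notation $O(\cdot)$ hides absolute constants, and $O_{k,\varepsilon}(\cdot)$ hides computable functions of $k$ and $\varepsilon$. Time is counted in arithmetic operations.

Split the coordinates into blocks $R$ and $B$, and let $M_S$ be the matrix with columns $\mu_1^S,\dots,\mu_k^S$. Conditional independence gives
$$\Gamma:=\mathbb E[x_Rx_B^\top]=M_R\,\mathrm{diag}(w)\,M_B^\top. \tag{1.1}$$
Here $M_B$ is an expected confusion matrix: it records how each bit in $B$ reports each true label. If it can be inverted, the vectors $w_j\mu_j^R$ are linear combinations of the observable columns of $\Gamma$.

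Li, Sussman and Kolaczyk (2021) use this principle to correct misclassified exposures in noisy networks. They invert an expected confusion matrix in a moment equation, obtain its unknown entries from conditionally independent replicates, and avoid the inverse where it is ill-conditioned. In our problem the block $B$ serves as the replicate. We will see that it can do so for $R$ as soon as it contains a certain set of at most $k$ coordinates. These coordinates may have no replicate of their own, and their location is unknown.

This leads to two questions. How much dependence can such coordinates hide from low-order moments? How can a learner account for it?

### 1.2 Related literature

The study of this learning problem goes back to Kearns et al. (1994). Freund and Mansour (1999) solved the case $k=2$. Feldman, O'Donnell and Servedio (2008) gave an algorithm with running time $(n/\varepsilon)^{O(k^3)}$. They also showed that mixtures encode decision trees, which suggests a lower bound of $n^{\Omega(\log k)}$.

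The best general bounds that we know of are due to Chen and Moitra (2019). Their algorithm takes time $(n/\varepsilon)^{O(k^2)}$, up to a factor depending on $k$. Their statistical query lower bound is $n^{\Omega(\sqrt k)}$, and comes from hiding a parity of $m$ bits in a mixture with about $m^2$ components.

More is known under additional assumptions. Allman, Matias and Rhodes (2009) and Gordon et al. (2024) identify the parameters under rank or separation conditions. In noisy population recovery the components are strings corrupted by bit flips (Wigderson and Yehudayoff, 2016). That case takes polynomial time for a known, fixed noise rate (De, Saks and Tang, 2016) and quasi-polynomial time for unknown rates (Lovett and Zhang, 2017).

Our learner borrows several tools:

- maximum-volume bases (Feldman, O'Donnell and Servedio, 2008; Awerbuch and Kleinberg, 2008);
- correlations between random blocks (Chaudhuri and Rao, 2008);
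- conditioning to remove dependence (Raghavendra and Tan, 2012);
- robust estimation of one product distribution (Diakonikolas et al., 2019).

Our structural proof is self-contained, but it has antecedents. Lemma 1 resembles the hyperplane restriction theorem of Green (1989), and we apply it by the sampling argument of Clarkson (1995). Lemma 2 uses multiplication matrices (Cox, Little and O'Shea, 2005) and a product relation of the kind used by Chen and Moitra. The link between commuting operators and algebraic curves in Livšic et al. (1995) guided the argument.

### 1.3 Our contributions and organization of the paper

We show that the largest parity that $k$ components can hide has $\Theta(k^{2/3})$ bits, and that this size governs the cost of learning. The upper bound on the exponent of $n$ falls from $O(k^2)$ to $O(k^{2/3})$, and the lower bound rises from $\Omega(\sqrt k)$ to $\Omega(k^{2/3})$.

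Section 2 states the structural theorem and the lower bound. Section 3 presents the learner. Section 4 illustrates the construction, and Section 5 discusses what remains open. Proofs are collected in the supplementary material that follows.

## 2 Impact of hidden dependence

### 2.1 Hidden sets

For a distribution $Q$ on a cube, let $\mathrm{dep}(Q)$ be the total variation distance from $Q$ to the product of its one-bit marginals. For functions $u_1,\dots,u_m$ write $u_S=\prod_{i\in S}u_i$, with $u_\emptyset=1$.

**Definition 1.** A *hidden set of size $m$ with $k$ components* consists of a set $Z$ of at most $k$ points, positive weights on $Z$ that sum to one, and real functions $u_1,\dots,u_m$ on $Z$ such that
$$\mathbb E\,u_S=0\quad(\emptyset\ne S\subsetneq[m]),\qquad \mathbb E\,u_{[m]}\ne0. \tag{2.1}$$
Let $m(k)$ be the largest size of such a set.

**Remark 1.** In a mixture, take $u_i(j)=\mu_{ji}-\mathbb E x_i$. Then $\mathbb E\,u_S=\mathbb E\prod_{i\in S}(x_i-\mathbb Ex_i)$. So (2.1) says that $m$ bits are dependent while every proper subset of them is independent.

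### 2.2 Size of hidden sets

**Theorem 1.** There are absolute constants $c,C>0$ such that, for all $k\ge1$,
$$c\,k^{2/3}\le m(k)\le C\,k^{2/3}.$$

The lower bound comes from rational functions on a smooth plane curve. A curve of degree $r$ has genus about $r^2/2$, and it hides about that many bits with about $r^3/2$ components. The upper bound shows that no configuration does substantially better. From now on, put $\bar m=\lfloor Ck^{2/3}\rfloor$.

**Corollary 1.** For all $k$ and $\eta>0$ there is a computable $\eta'>0$ with the following property. Let $Q$ be a mixture of $k$ product distributions on at most $k$ bits. If every marginal of $Q$ on at most $\bar m$ bits has $\mathrm{dep}\le\eta'$, then $\mathrm{dep}(Q)\le\eta$.

### 2.3 Lower bounds for learning

A *statistical query algorithm* with tolerance $\tau$ accesses $P$ only through estimates of $\mathbb E_P\phi$, accurate to within $\tau$, for functions $\phi$ with values in $[-1,1]$. Let $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$.

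**Theorem 2.** Let $m=m(k)\le n$. There is $\theta_k>0$ such that, for every $0<\theta\le\theta_k$ and every $m$-set $S\subseteq[n]$,
$$P_{S,\theta}(x)=2^{-n}\big(1+\theta\chi_S(x)\big)$$
is a mixture of at most $k$ product distributions. For $\varepsilon=\theta/10$ the following hold.

1. A statistical query learner that makes $q$ queries of tolerance $\tau$ has $q/\tau^2\ge\frac23\binom nm-1$.
2. Any learner distinguishes $P_{S,\theta}$, with $S$ unknown, from the uniform distribution, after $O(\theta^{-2})$ evaluations of its output.

The task in part 2 contains the problem of detecting a noisy parity of $m-1$ bits. That problem is widely conjectured to need time $n^{\Omega(m)}$ for every fixed $\theta\in(0,1)$. The best known algorithms have exponents linear in $m$ (see Valiant, 2015).

## 3 Accounting for hidden dependence

The learner places most coordinates in $R$ and a small random fraction in $B$. It recovers the components on $R$ from (1.1). It then models $x_B$ given $x_R$, and only this second stage needs a search.

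### 3.1 Method-of-moments estimators

Choose $H\subseteq[n]$ so that the rows of $M_{[n]}$ indexed by $H$ form a basis of maximum volume for its row space. Then $|H|\le k$. By Cramer's rule, every row is a combination of these rows with coefficients in $[-1,1]$. The set $H$ appears only in the analysis.

**Proposition 1.** Suppose that $H\subseteq B$ and $\|\hat\Gamma-\Gamma\|\le\zeta$ in operator norm. Let $\Pi$ project onto the top $k$ left singular vectors of $\hat\Gamma$. Then, for every $j$,
$$w_j\|(I-\Pi)\mu_j^R\|_2^2\le2\zeta\sqrt{nk}.$$

No condition number appears in this bound. It remains to locate each mean within the subspace. Total variation is sensitive to means near $0$ and $1$, so we work with $z=(x_R,\mathbf 1-x_R)\in\{0,1\}^N$, where $N=2|R|$, and use reweighted least squares.

**Algorithm 1 (Estimating one component).**

*Input:* a subspace $\mathcal U\subseteq\mathbb R^N$ of dimension at most $d$, an accuracy $\eta\in(0,1/2)$, and samples of $z$.

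Set $e=\mathbf 1$. Repeat the following $t_*=\lceil\log_2\log_2(N/\eta^2)\rceil+1$ times.

1. Let $\bar z$ be the average of $\lceil16d^2/\eta^2\rceil$ fresh samples. Let $b$ be its orthogonal projection onto $\mathcal U$ in the norm $\|v\|_e^2=\sum_iv_i^2/e_i$.
2. Compute the leverages $\ell_i=\max\{v_i^2/e_i:v\in\mathcal U,\ \|v\|_e\le1\}$. Put $\lambda_i=(\ell_i/d+1/N)/2$ and $\Delta_i=\eta\sqrt{e_i\lambda_i}$.
3. Replace $e_i$ by $\max\{b_i+\Delta_i,\ \eta^2/N\}$.

*Output:* the product distribution in which bit $i$ has mean $b_i^+/(b_i^++b_{i'}^+)$. Here $b^+$ is the positive part of the last $b$, the entry $i'$ corresponds to $1-x_i$, and $0/0$ is read as $1/2$.

**Proposition 2.** Suppose that the samples come from one product distribution, and that $\mathbb Ez$ is within Euclidean distance $\eta^2/(2N)$ of $\mathcal U$. With probability at least $2^{-t_*}$, the output is within total variation $7\eta$ of that distribution.

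Algorithm 1 uses only $O_{d,\eta}(\log\log N)$ samples. We can therefore run it on unlabelled data and wait until all its samples happen to share a label.

### 3.2 Conditioning on the remaining coordinates

Let $\eta$ be a small absolute multiple of $\varepsilon^5$, and take $\eta'$ from Corollary 1. Put $\beta=\eta\eta'2^{-k}$ and $g=\lceil2\eta^{-2}\ln k\rceil+1$. For a statistic $Y=Y(x_R)$ and disjoint sets $J,T\subseteq B$, define
$$\mathrm{dep}_J(T)=\mathbb E\,\mathrm{dep}\big(P(x_T\mid Y,x_J)\big).$$

We use the following theorem of Diakonikolas et al. (2019) as a *robust learner*. Suppose that a distribution on $\{0,1\}^n$ is within total variation $\alpha$ of a product distribution. Using $\mathrm{poly}(n,1/\alpha,\log(1/\delta))$ samples and time, one can find, with probability $1-\delta$, a product distribution within $O(\sqrt{\alpha\log(1/\alpha)})$ of it.

**Algorithm 2 (One trial).** Each step uses fresh samples.

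1. Put each coordinate in $B$ independently with probability $1/g$, and let $R=[n]\setminus B$.
2. Estimate $\Gamma$ and compute $\Pi$. Let $\mathcal U=\{(v,\,c\mathbf 1-v):v\in\mathrm{range}\,\Pi,\ c\in\mathbb R\}$.
3. Run Algorithm 1 $k$ times with $d=k+1$, obtaining $Q_1,\dots,Q_k$. Draw $\hat w$ uniformly from the probability vectors whose entries are multiples of $1/\lceil k/\eta\rceil$. Put $Q_R=\sum_j\hat w_jQ_j$. Let $Y(x_R)$ be the posterior of the label in this model, with entries rounded down to multiples of $\eta/k$.
4. Start with $J=\emptyset$. Estimate $\mathrm{dep}_J(T)$ to within $\beta/4$ for all $T\subseteq B\setminus J$ with $|T|\le\bar m$. If an estimate exceeds $\beta/2$, add that $T$ to $J$ and repeat. Make at most $8(\bar m+1)^2\beta^{-2}\ln k$ additions.
5. Estimate the conditional law $\hat P(x_J\mid Y)$ empirically. For each value of $(Y,x_J)$, apply the robust learner with $\alpha=\sqrt\eta$ to the conditional samples of $x_{B\setminus J}$, obtaining $Q_{Y,x_J}$. Use uniform distributions where there are too few samples.

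*Output:* $Q(x)=Q_R(x_R)\,\hat P(x_J\mid Y)\,Q_{Y,x_J}(x_{B\setminus J})$.

The full learner runs independent trials and selects one output by a Scheffé tournament (Devroye and Lugosi, 2001). Given $h$ hypotheses, one of which is within $\varepsilon$ of $P$, the tournament returns one within $O(\varepsilon)$ with probability $0.9$. It uses $\mathrm{poly}(h,1/\varepsilon)$ samples and calls to the hypotheses.

### 3.3 Accuracy and running time

**Theorem 3.** Mixtures of $k$ product distributions on $\{0,1\}^n$ can be learned to total variation error $\varepsilon$ with $O_{k,\varepsilon}(n^{O(1)})$ samples in time $O_{k,\varepsilon}(n^{O(k^{2/3})})$.

Theorems 1–3 together give the following.

**Corollary 2.** Under the sparse parity conjecture of Section 2.3, the best exponent $c(k)$ for which learning is possible in time $O_{k,\varepsilon}(n^{c(k)})$ is $\Theta(k^{2/3})$.

## 4 Illustration: plane curves of small degree

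A curve of degree $r$ gives a hidden set of size $m=(r-1)(r-2)/2+1$ with at most $mr$ components. Table 4.1 compares this count with $m^2$, the order of the earlier construction.

*Table 4.1. Components sufficient to hide a parity of $m$ bits.*

| degree $r$ | 5 | 10 | 20 | 40 |
|---|---|---|---|---|
| hidden bits $m$ | 7 | 37 | 172 | 742 |
| components $mr$ | 35 | 370 | 3,440 | 29,680 |
| $m^2$ | 49 | 1,369 | 29,584 | 550,564 |

## 5 Discussion

We have determined the exponent of $n$ for learning mixtures of product distributions, up to a constant factor. Moment inversion handles almost all coordinates in time polynomial in $n$ with an absolute exponent. The growth of the exponent with $k$ comes entirely from the search in Step 4.

Several limitations remain. Our dependence on $k$ and $\varepsilon$ is computable but not explicit, and we do not obtain a polynomial dependence on $1/\varepsilon$. The algorithm of Chen and Moitra therefore remains preferable when $\varepsilon$ is very small relative to $n$. The bias $\theta_k$ in Theorem 2 is also not explicit. Our output can be sampled and evaluated, but it is not a mixture of $k$ products. Finally, the lower bound is unconditional only for statistical query algorithms.

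## Supplementary Materials

### A Proof of Theorem 1

#### A.1 Lower bound

Fix $r\ge4$, and put $g_0=(r-1)(r-2)/2$ and $m=g_0+1$. We construct a hidden set of size $m$ with at most $mr\le r^3/2$ components. Taking $r=\lfloor(2k)^{1/3}\rfloor$ then proves the bound for large $k$, and $m(k)\ge1$ covers the other cases.

We use three classical facts (Griffiths and Harris, 1978).

- A smooth projective plane curve of degree $r$ is irreducible and has genus $g_0$.
- At all but finitely many points $p$, the exceptions being the Weierstrass points, a rational function with no pole outside $p$ and a pole of order at most $g_0$ at $p$ is constant.
- For an effective divisor $D$, the space $\mathcal L(D)$ of rational functions with poles bounded by $D$ has dimension at most $\deg D+1$.

**The functions.** Let $\mathcal C$ be the curve $\prod_{l=1}^r(y-lz)=x^r$. It is smooth because the left side has no repeated factor. The line $x=0$ meets $\mathcal C$ in $r$ distinct real points, and hence so does every nearby real line.

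Choose a real non-Weierstrass point $p\in\mathcal C$ close to $(0:1:1)$. Choose distinct real lines $\ell_1,\dots,\ell_m$ through $p$, each meeting $\mathcal C$ in $r$ distinct real points. Let $\mathcal X$ be the infinite set of real points of $\mathcal C$ that lie on none of these lines. Pick $p_0\in\mathcal X$ and a real line $\ell_0$ through $p_0$ that misses $p$. Identifying lines with linear forms, define
$$u_i=\ell_0/\ell_i .$$

Each $u_i$ vanishes at $p_0$ and has a simple pole at $p$. Its other poles are real and simple. Since the lines meet only at $p$, no other pole is shared by two of the functions.

Let $V$ be the real span of the $u_S$ with $\emptyset\ne S\subsetneq[m]$. Its elements have a pole of order at most $m-1=g_0$ at $p$, so $u_{[m]}\notin V$. Let $D$ be the divisor of degree $mr$ cut out by $\ell_1\cdots\ell_m$. The space $V+\mathbb Ru_{[m]}$ consists of elements of $\mathcal L(D)$ that vanish at $p_0$, so its dimension is at most $mr$.

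**The weights.** Suppose that $f\in V$ is nonnegative on $\mathcal X$. A simple pole at a real point would force a change of sign, so $f$ has no pole outside $p$. Hence $f$ is constant, and $f=f(p_0)=0$. It follows that the evaluations at points of $\mathcal X$ lie in no closed half-space of $V^*$ through the origin. They therefore generate $V^*$ as a convex cone.

A rational function is determined by its values on $\mathcal X$. So there is a finitely supported signed measure $\psi=\psi_+-\psi_-$ on $\mathcal X$ with $\psi(V)=0$ and $\psi(u_{[m]})=1$. Choose a finitely supported measure $\nu\ge0$ that agrees with $-\psi_+$ on $V$.

Both $\nu+\psi_+$ and $\nu+\psi_-$ are nonnegative and annihilate $V$. Their values on $u_{[m]}$ differ, so one of these values is nonzero. By Carathéodory's theorem for cones, that measure can be replaced by a nonnegative one on at most $mr$ points with the same values on $V+\mathbb Ru_{[m]}$. Normalizing it gives (2.1). $\square$

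#### A.2 Notation for the upper bound

Fix a hidden set of size $m$ and put $r=\lceil k/m\rceil$. It suffices to prove $m\le C_0r^2$ for an absolute constant $C_0$. Indeed, $r=1$ when $m>k$, and $r\le2k/m$ otherwise. Assume for contradiction that $m>C_0r^2$, with $C_0$ large.

Let $V_S\subseteq\mathbb C^Z$ be the span of $\{u_T:T\subseteq S\}$, and let $d(S)=\dim V_S$. For a subspace $X$, let $X_S$ be the span of the products $fv$ with $f\in X$ and $v\in V_S$. We abbreviate $X_{\{j\}}$ to $X_j$. Condition (2.1) has two consequences.

**(P1)** If $S$ and $T$ are disjoint and $S\cup T\ne[m]$, then the mean-zero parts of $V_S$ and $V_T$ are orthogonal. Since the weights are positive, $V_S\cap V_T$ consists of the constants.

**(P2)** If $\emptyset\ne S\subsetneq[m]$, then $u_S$ is not a linear combination of the $u_T$ with $T\subsetneq S$. To see this, multiply by $u_{[m]\setminus S}$ and take expectations.

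The plan is to use (P2) to build a large subspace of $V_S\cap V_T$, where $S$ and $T$ overlap in few coordinates. This will contradict (P1).

Let $\mathbb K$ be the algebraically closed field of Puiseux series in $s$ over $\mathbb C$. Write $\mathrm{ord}$ for the lowest exponent of a series. A vector in $\mathbb K^Z$ is a series with coefficients in $\mathbb C^Z$. It lies in the $\mathbb K$-span $\mathbb KX$ exactly when all its coefficients lie in $X$.

Given $A\subseteq[m]$ and $a\notin A$, put
$$\rho=(1-su_a)^{-1},\qquad \mathcal R=\rho\,\mathbb KV_A,\qquad \delta=d(A\cup a)-d(A).$$
Call $j\notin A\cup a$ *regular for $(A,a)$* if
$$u_jV_A\subseteq\mathbb KV_A+(1-su_a)\,\mathbb KV_{A\cup j}.$$
Multiplying by $\rho$ shows that a regular $j$ satisfies
$$u_j\mathcal R\subseteq\mathcal R+\mathbb KV_{A\cup j}. \tag{A.1}$$

For $X\supseteq V_A$, define
$$\mathcal Q(X)=(\mathcal R+\mathbb KX)/\mathbb KX .$$
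Multiplication by $1-su_a$ identifies $\mathcal Q(V_A)$ with $\mathbb KV_{A\cup a}/(1-su_a)\mathbb KV_A$, which has dimension $\delta$. Every $\mathcal Q(X)$ is a quotient of this space. We say that $T$ *collapses* $X$ if the natural map $\mathcal Q(X)\to\mathcal Q(X_T)$ has a nonzero kernel.

#### A.3 Three lemmas

**Lemma 1.** Fix $A'\subseteq[m]$ and $j\notin A'$. There are at most $d(A'\cup j)-d(A')$ elements $a\in A'$ such that $j$ is not regular for $(A'\setminus a,a)$.

*Proof.* Take independent indeterminates $s_b$ for $b\in A'$, and put $h_b=1-s_bu_b$. Regularity is a rank condition over $\mathbb C(s)$. So for each such $a$ there is a linear functional $\psi_a$, with coefficients in $\mathbb C(s_a)$, that vanishes on
$$V_{A'\setminus a}+h_aV_{(A'\setminus a)\cup j}$$
but not on $u_jV_{A'\setminus a}$. In particular $\psi_a$ vanishes on $V_{A'}$.

Put $f_a=u_j\prod_{b\in A'\setminus a}h_b$. For $b\ne a$ we have $\psi_b(f_a)=0$, because $f_a$ contains the factor $h_b$. On the other hand,
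$$\psi_a(f_a)=\sum_{T\subseteq A'\setminus a}\psi_a(u_ju_T)\prod_{b\in T}(-s_b)$$
is a nonzero polynomial in the other indeterminates. Hence the $f_a$ are linearly independent modulo $V_{A'}$ over $\mathbb C(s_b:b\in A')$. They lie in the span of $V_{A'\cup j}$, which proves the bound. $\square$

In the next two lemmas $A$ and $a$ are fixed.

**Lemma 2.** Let $E$ and $G$ be disjoint sets of regular coordinates with $|G|>\delta$, and let $V_A\subseteq X\subseteq V_{A\cup E}$. Suppose that no subset of $G$ of size at most two collapses $X$. Then there are a vector $\kappa\in\mathcal R\setminus\mathbb KX$, a set $G'\subseteq G$ with $|G\setminus G'|\le\delta$, and scalars $\omega_j\in\mathbb K$ such that
$$\mathrm{ord}\,\omega_j<0\quad\text{and}\quad(u_j-\omega_j)\kappa\in\mathbb KX_j\qquad(j\in G'). \tag{A.2}$$

*Proof.* Let $j\in G$ and $\kappa\in\mathcal R$. By (A.1) there is $\kappa'\in\mathcal R$ with $u_j\kappa-\kappa'\in\mathbb KX_j$. Since $\{j\}$ does not collapse $X$, the rule $U_j[\kappa]=[\kappa']$ defines a linear operator on $\mathcal Q(X)$.

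By induction, for distinct $j_1,\dots,j_h\in G$, any representative of $U_{j_1}\cdots U_{j_h}[\kappa]$ satisfies
$$u_{j_1}\cdots u_{j_h}\kappa\equiv U_{j_1}\cdots U_{j_h}[\kappa]\pmod{\mathbb KX_{\{j_1,\dots,j_h\}}}. \tag{A.3}$$
No pair collapses $X$, so the case $h=2$ shows that the $U_j$ commute.

Put the $U_j$ in upper triangular form simultaneously. Let $\omega_{lj}$ be the $l$th diagonal entry of $U_j$, for $l\le\delta':=\dim\mathcal Q(X)$. Define
$$I_l=\{j\in G:\mathrm{ord}\,\omega_{lj}\ge0\}.$$
Each tuple $(\omega_{lj})_{j\in G}$ is the eigenvalue tuple of a common eigenvector, because the operators commute. So if $|I_l|<\delta'$ for some $l$, we take that eigenvector and $G'=G\setminus I_l$, and (A.2) holds.

Otherwise, choose distinct $j_l\in I_l$ and let $S=\{j_1,\dots,j_{\delta'}\}$. This includes the case $\delta'=0$, with $S=\emptyset$. Triangularity gives $\prod_l(U_{j_l}-\omega_{lj_l})=0$. Put
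$$F=\prod_l(u_{j_l}-\omega_{lj_l}),\qquad S'=A\cup E\cup S.$$
By (A.3), $F\mathcal R\subseteq\mathbb KX_S\subseteq\mathbb KV_{S'}$. Starting from $\rho u_A\in\mathcal R$ and applying (A.1) to each $j\in E$, we also get $\rho u_{A\cup E}\in\mathcal R+\mathbb KV_{A\cup E}$. Therefore
$$v:=F\rho\,u_{A\cup E}\in\mathbb KV_{S'}.$$
Since $(1-su_a)v=Fu_{A\cup E}$ lies in the same space, so does $u_av$.

All the $\omega_{lj_l}$ have nonnegative order. So the coefficient of $s^0$ in $u_av$ equals $u_{S'\cup a}$ plus a combination of products over proper subsets of $S'\cup a$. This coefficient lies in $V_{S'}$. Since $|G|>|S|$, we have $S'\cup a\ne[m]$, and (P2) is contradicted. $\square$

**Lemma 3.** Suppose that $\kappa\notin\mathbb KX$ satisfies (A.2). Let $f$ be the lowest-order coefficient of $\kappa$ that is not in $X$. Then $f\in X_j$ for every $j\in G'$.

*Proof.* Delete the terms of $\kappa$ that precede $f$. They lie in $\mathbb KX$, so (A.2) still holds. Since $\mathrm{ord}\,\omega_j<0$, the lowest coefficient of $(u_j-\omega_j)\kappa$ is now a nonzero multiple of $f$. $\square$

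#### A.4 Proof of the upper bound

**(i) Choosing $A$ and $a$.** Let $D(i)$ be the mean of $d(S)$ over all $i$-sets $S$. For $1\le i\le m/2$, take $\lfloor(m-1)/i\rfloor\ge m/(2i)$ disjoint random $i$-sets. By (P1), the numbers $d(S)-1$ for these sets sum to at most $k$. Hence
$$D(i)\le1+2ri.$$

Choose $\alpha$ uniformly from $\{100r,\dots,200r-1\}$. Then choose a uniform $\alpha$-set $A$ and a uniform $a\notin A$. Telescoping gives
$$\mathbb E\delta=\mathbb E[D(\alpha+1)-D(\alpha)]\le4r,\qquad \mathbb E[D(\alpha+2)-D(\alpha+1)]\le5r.$$

Let $j$ be uniform outside $A\cup a$. Given $A\cup a$ and $j$, the element $a$ is uniform in $A\cup a$. By Lemma 1, $j$ therefore fails to be regular with probability at most $5r/(100r)=1/20$. Markov's inequality shows that, with probability at least $0.8$,
$$\delta\le40r\quad\text{and at least }m/4\text{ coordinates are regular.} \tag{A.4}$$

**(ii) A small intersection.** Choose $\varphi$ uniformly from $[1/3,2/3]$. Independently give each coordinate outside $A\cup a$ colour 1 with probability $\varphi$, and colour 2 otherwise. Let $W_1$ and $W_2$ be the colour classes, and put
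$$\Omega=V_{A\cup W_1}\cap V_{A\cup W_2}.$$
By (P1), $\Omega\cap V_{W_1}$ consists of the constants. Thus
$$\dim\Omega\le1+d(A\cup W_1)-d(W_1).$$

If $\varphi$ were uniform on $[0,1]$, then $|W_1|$ would be uniform on its $m-\alpha$ possible values. So, given $\alpha$, each value has probability at most $3/(m-\alpha)$. As $\sum_i(D(i+\alpha)-D(i))\le\alpha k$, we obtain
$$\mathbb E\,[d(A\cup W_1)-d(W_1)]\le\mathbb E\frac{3\alpha k}{m-\alpha}\le1200r^2.$$
With $\Lambda=1+12000r^2$, it follows that
$$\mathbb P(\dim\Omega>\Lambda)\le0.1. \tag{A.5}$$

**(iii) A large intersection.** Fix $A$ and $a$ satisfying (A.4), and fix $\varphi$. We reveal colours gradually.

Start with $X=V_A$ and with a pool $G$ of all regular coordinates. To *examine* a coordinate means to reveal its colour and remove it from $G$. Let $E_1$ and $E_2$ be the examined coordinates of each colour. We maintain
$$V_A\subseteq X\subseteq V_{A\cup E_1}\cap V_{A\cup E_2}\subseteq\Omega, \tag{A.6}$$
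and we stop as soon as $\dim X>\Lambda$ or $|G|\le\delta$. The process runs in rounds, each with up to two phases.

*Phase 1.* Set $\mathcal N=0\subseteq\mathcal Q(X)$. While some $T\subseteq G$ of size at most two collapses $X$, choose a nonzero class $[\kappa]$ in its kernel, with $\kappa\in\mathcal R$. Then $\kappa\in\mathbb KX_T$. Examine $T$ and proceed as follows.

- If $[\kappa]\notin\mathcal N$ and all of $T$ has colour 1, replace $\mathcal N$ by $\mathcal N+\mathbb K[\kappa]$.
- If $[\kappa]\in\mathcal N$ and all of $T$ has colour 2, add all coefficients of $\kappa$ to $X$ and end the round.
- Otherwise do nothing.

Every representative of a class in $\mathcal N$ lies in $\mathbb KV_{A\cup E_1}$. In the second case $\kappa$ also lies in $\mathbb KV_{A\cup E_2}$, so (A.6) is preserved.

Each attempt triggers one of the first two cases with conditional probability at least $1/9$. This can happen at most $\delta+1$ times in a round. So the phase removes at most $18(\delta+1)$ coordinates in expectation.

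*Phase 2.* If no collapsing set of size at most two remains, apply Lemma 2 with $E=E_1$ and replace $G$ by $G'$. While $\kappa\notin\mathbb KX$, do the following. Take $f$ from Lemma 3, examine coordinates until both colours have appeared, and replace $X$ by $X+\mathbb Cf$.

Since $f\in X_j$ for every $j$ in the pool, (A.6) is preserved. Enlarging $X$ also preserves (A.2). Each such step raises $\dim X$ by one and examines at most four coordinates in expectation.

*Counting.* A completed round puts into $\mathbb KX$ an element of $\mathcal R$ that was not there before, so it lowers $\dim\mathcal Q(X)$. No round can start with $\mathcal Q(X)=0$: in that case nothing collapses $X$, and Lemma 2 would give a nonzero class. Hence the process stops within $\delta$ rounds. The expected number of coordinates removed from the pool is at most
$$\delta(19\delta+18)+4\Lambda=O(r^2).$$

The pool starts with at least $m/4>C_0r^2/4$ coordinates. For large $C_0$, Markov's inequality shows that the process stops with $\dim X>\Lambda$ with probability at least $1/2$. By (A.4) and (A.6), $\mathbb P(\dim\Omega>\Lambda)\ge0.4$. This contradicts (A.5) and completes the proof of Theorem 1. $\square$

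### B Proofs of the other results in Section 2

#### B.1 Proof of Corollary 1

Suppose that a mixture is not a product distribution. Then some centred moment $\mathbb E\prod_{i\in T}(x_i-\mathbb Ex_i)$ with $T\ne\emptyset$ is nonzero. By Remark 1, a minimal such $T$ gives a hidden set, after components of weight zero are dropped. So $|T|\le\bar m$, and the marginal on $T$ has positive $\mathrm{dep}$.

For each number of bits up to $k$, the parameters with $\mathrm{dep}(Q)\ge\eta$ form a compact set. On this set, the largest $\mathrm{dep}$ of a marginal on at most $\bar m$ bits is continuous and positive. Any $\eta'$ below all these minima works. For rational $\eta$ and $\eta'$ the required property is a first-order statement over the reals, so Tarski's decision procedure finds a valid $\eta'$. $\square$

#### B.2 Proof of Theorem 2

Take a hidden set of size $m$, indexed by $S$. Rescale the $u_i$ so that $|u_i|\le1$ and $\theta_k:=\mathbb Eu_S>0$. Shrinking one of them gives any $\theta\in(0,\theta_k]$.

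In component $z\in Z$, let $(-1)^{x_i}$ have mean $u_i(z)$ for $i\in S$ and mean zero for $i\notin S$. Expanding
$$2^{-n}\,\mathbb E_z\prod_{i\in S}\big(1+u_i(z)(-1)^{x_i}\big)$$
and using (2.1) gives $P_{S,\theta}$. This distribution is at total variation distance $\theta/2$ from the uniform distribution $U$ and from every $P_{S',\theta}$ with $S'\ne S$.

For part 1 we follow the argument of Blum et al. (1994). Answer each query $\phi$ by $\mathbb E_U\phi$ whenever this is valid. The error of that answer is $\theta|\hat\phi(S)|$. By Parseval's identity, it exceeds $\tau$ for at most $\tau^{-2}$ sets $S$.

Fix the learner's random seed. For all but $q/\tau^2$ sets $S$ it sees the same answers and gives the same output, which is accurate for at most one of them. Averaging over seeds gives $q/\tau^2+1\ge\frac23\binom nm$.

For part 2, note that $U$ is also a mixture. Run the learner and estimate
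$$\mathrm{TV}(Q,U)=\mathbb E_U(1-2^nQ(x))_+$$
to within $\theta/10$. If the learner succeeds, this distance is at most $\theta/10$ for input $U$ and at least $4\theta/10$ for input $P_{S,\theta}$. $\square$

### C Proofs of the results in Section 3

#### C.1 Proof of Proposition 1

Since $H\subseteq B$, we have $M_R=KM_B$ for a matrix $K$ whose rows have at most $k$ nonzero entries, all in $[-1,1]$. Thus $\|K\|\le\sqrt{nk}$. By (1.1),
$$\sum_jw_j\,\mu_j^R(\mu_j^R)^\top=\Gamma K^\top.$$
Because $\Gamma$ has rank at most $k$, we have $\|(I-\Pi)\hat\Gamma\|\le\zeta$, and so $\|(I-\Pi)\Gamma\|\le2\zeta$. Multiply the identity by $I-\Pi$ on both sides. Each summand is positive semidefinite, so each has norm at most $2\zeta\sqrt{nk}$. $\square$

#### C.2 Proof of Proposition 2

Put $\nu=\mathbb Ez$. For a bit with mean $\mu$,
$$\mathrm{Var}\big(c_1x+c_2(1-x)\big)\le2c_1^2\mu+2c_2^2(1-\mu),$$
so $\mathrm{Cov}(z)\preceq2\,\mathrm{diag}(\nu)$. The leverages sum to at most $d$, so $\sum_i\lambda_i\le1$.

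**One round.** Suppose that $e_i\ge\max\{\nu_i,\eta^2/N\}$ for all $i$, as is true initially. Let $\Pi_e$ be the weighted projection. Then $\mathbb E\|\Pi_e(\bar z-\nu)\|_e^2\le\eta^2/(8d)$. With probability at least $1/2$, therefore,
$$\|\Pi_e(\bar z-\nu)\|_e\le\frac{\eta}{2\sqrt d}.$$
The assumption on $\mathcal U$ gives $\|\nu-\Pi_e\nu\|_e\le\eta/(2\sqrt N)$. Combining the two bounds,
$$|b_i-\nu_i|\le\frac{\eta\sqrt{e_i}}2\Big(\sqrt{\ell_i/d}+\sqrt{1/N}\Big)\le\Delta_i. \tag{C.1}$$
The new value $e_i'$ then satisfies
$$\max\{\nu_i,\eta^2/N\}\le e_i'\le\nu_i+2\Delta_i+\eta^2/N.$$
Hence (C.1) holds in every round with probability at least $2^{-t_*}$. Assume from now on that it does.

**Convergence.** Put $\xi_i=(e_i-2\nu_i)_+$ and $\Xi=\sum_i\xi_i$. Since $e_i\le2\nu_i+\xi_i$,
$$2\Delta_i\le\nu_i+2\eta^2\lambda_i+2\eta\sqrt{\xi_i\lambda_i}.$$
By Cauchy–Schwarz, the next value of $\Xi$ is at most $3\eta^2+2\eta\sqrt\Xi$. So each round reduces $\max\{1,\Xi/(9\eta^2)\}$ to at most its square root. Initially $\Xi\le N$. At the start of the last round, therefore, $\Xi\le18\eta^2$.

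**The output.** In the last round, (C.1) gives
$$\big(\sqrt{b_i^+}-\sqrt{\nu_i}\big)^2\le\min\{\Delta_i,\ \Delta_i^2/\nu_i\}.$$
If $\xi_i\le\nu_i$, then $e_i\le3\nu_i$ and the right side is at most $3\eta^2\lambda_i$. Otherwise $e_i\le3\xi_i$ and it is at most $\eta\sqrt{3\xi_i\lambda_i}$. The sum over $i$ is thus at most $(3+\sqrt{54})\eta^2\le11\eta^2$.

Normalizing each pair $(\sqrt{b_i^+},\sqrt{b_{i'}^+})$ to unit length at most doubles its distance from the unit vector $(\sqrt{\nu_i},\sqrt{\nu_{i'}})$. Squared Hellinger distance is subadditive over products. So the total variation distance is at most $\sqrt{44}\,\eta\le7\eta$. $\square$

#### C.3 Proof of Theorem 3

We show that one trial has error $O(\eta^{1/5})$ with probability at least $(\log(n+2))^{-O_{k,\varepsilon}(1)}$. Information is measured in nats.

**(i) The split.** With probability at least $g^{-k}$ we have $H\subseteq B$. Given this, $D:=B\setminus H$ is distributed as one part of a random partition of $[n]\setminus H$ into $g$ parts, and $R$ is the union of the other parts.

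For disjoint $S$ and $S'$, conditional independence gives
$$I(L;x_S\mid x_{S'})=\mathrm{Ent}(x_S\mid x_{S'})-\mathrm{Ent}(x_S\mid L),$$
which cannot increase when $S'$ grows. By the chain rule, the informations of the $g$ parts, each conditioned on all the others, sum to at most $\ln k$. So, with conditional probability at least $1/2$,
$$I(L;x_D\mid x_R)\le 2g^{-1}\ln k\le\eta^2. \tag{C.2}$$

**(ii) The block $R$.** Call $j$ *heavy* if $w_j\ge\eta/k$. Take $\zeta$ to be a small constant times $n^{-5/2}$. With $O_{k,\varepsilon}(n^{O(1)})$ samples, $\|\hat\Gamma-\Gamma\|\le\zeta$ with probability at least $1/2$. By Proposition 1, every heavy component then satisfies the distance condition of Proposition 2.

Consider the event that, for each heavy $j$, all samples in the $j$th run of Algorithm 1 have label $j$ and that run succeeds. Its probability is at least
$$\big((\eta/k)^{\lceil16d^2/\eta^2\rceil}/2\big)^{kt_*}\ge(\log(n+2))^{-O_{k,\varepsilon}(1)}.$$
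Independently, $\|\hat w-w\|_1\le2\eta$ with constant probability. On these events, the fitted joint law of $(L,x_R)$ is within total variation $9\eta$ of the true one.

Let $p$ and $\hat p$ be the true and fitted posteriors of $L$ given $x_R$. Define $\hat p$ arbitrarily where $Q_R$ vanishes. The expectation $\mathbb E\|p-\hat p\|_1$ is at most twice the $\ell_1$ distance between the joint laws. Hence $\mathbb E\|p-Y\|_1=O(\eta)$. For $p_Y=\mathbb E[p\mid Y]$, Jensen's inequality then gives
$$\mathbb E\|p-p_Y\|_1=O(\eta). \tag{C.3}$$
In particular, $P$ is within $O(\eta)$ of $P(x_R)\,P(x_B\mid Y)$.

**(iii) The coordinates in $D$.** By (C.2) and Pinsker's inequality,
$$\mathbb E\,\mathrm{TV}\big(P_L^D,\ P(x_D\mid x_R)\big)\le\eta.$$
The triangle inequality gives
$$\mathbb E\sum_{j,j'}p_jp_{j'}\,\mathrm{TV}(P_j^D,P_{j'}^D)\le2\eta.$$
By (C.3), the same sum with $p_Y$ in place of $p$ is $O(\eta)$. Choosing the best $j'$ for each value of $Y$, we obtain an index $j(Y)$ with
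$$\mathbb E\,\mathrm{TV}\big(P_L^D,\ P_{j(Y)}^D\big)=O(\eta). \tag{C.4}$$

**(iv) The search.** The variable $(Y,x_J,x_T)$ takes a constant number of values, and $\mathrm{dep}_J(T)$ is an $O(\bar m)$-Lipschitz function of its law. So $O_{k,\varepsilon}(\log(n+2))$ samples per stage make all the estimates in Step 4 accurate with probability at least $0.9$. Assume that they are.

Whenever $T$ is added, $\mathrm{dep}_J(T)>\beta/4$. Given $(L,Y,x_J)$, the bits $x_T$ have the product law $P_L^T$. Comparing with this law, both jointly and bit by bit, gives
$$\mathrm{dep}_J(T)\le(\bar m+1)\,\mathbb E\,\mathrm{TV}\big(P_L^T,\ P(x_T\mid Y,x_J)\big)\le(\bar m+1)\sqrt{\tfrac12 I(L;x_T\mid Y,x_J)}.$$
So each addition raises $I(L;Y,x_J)$ by more than $\beta^2/(8(\bar m+1)^2)$. This information never exceeds $\ln k$, so the cap in Step 4 blocks no addition. At the end, $\mathrm{dep}_J(T)\le\beta$ for all $T\subseteq B\setminus J$ with $|T|\le\bar m$.

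Given $(Y,x_J)$, the law of $x_{H\setminus J}$ is a mixture of $k$ products on at most $k$ bits. Apply Markov's inequality to each of its at most $2^k$ marginals on at most $\bar m$ bits. Outside an event of probability $2^k\beta/\eta'=\eta$, all of them have $\mathrm{dep}\le\eta'$. By Corollary 1, the conditional law of $x_{H\setminus J}$ is then within $\eta$ of a product.

By (C.4), the conditional law of $x_{B\setminus J}$ is within $O(\eta)$, on average, of
$$P(x_{H\setminus J}\mid Y,x_J)\otimes P_{j(Y)}^{D\setminus J}.$$
Its expected distance from the set of product distributions is therefore $O(\eta)$.

**(v) The output.** Values of $(Y,x_J)$ for which that distance exceeds $\sqrt\eta$ have total probability $O(\sqrt\eta)$. Values whose probability is below $\eta$ divided by the number of values have total probability at most $\eta$.

For all other values, $O_{k,\varepsilon}(n^{O(1)})$ samples suffice for Step 5. With probability at least $1/2$, every $\hat P(x_J\mid Y)$ that arises from such a value has error at most $\eta$, and every robust estimate has error $O(\eta^{1/4}\sqrt{\log(1/\eta)})$. Together with part (ii), this gives
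$$\mathrm{TV}(P,Q)=O(\eta^{1/5}).$$

Every trial returns a distribution that can be sampled and evaluated. It uses $O_{k,\varepsilon}(n^{O(1)})$ samples and $O_{k,\varepsilon}(n^{\bar m+O(1)})$ time. Since $(\log(n+2))^{O_{k,\varepsilon}(1)}=O_{k,\varepsilon}(n)$, running $O_{k,\varepsilon}(n)$ trials produces a successful one with probability $0.9$. The tournament then returns a hypothesis with error $O(\eta^{1/5})$, which is at most $\varepsilon$ by the choice of $\eta$. As $\bar m=O(k^{2/3})$, the theorem follows. $\square$
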